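# Vertex Planarization and Graph Genus in Single-Exponential Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the Vertex Planarization problem, we are given an $n$-vertex graph and an integer $k$, and must decide whether deleting at most $k$ vertices makes the graph planar. Jansen, Lokshtanov and Saurabh solved it in time $2^{O(k\log k)}n$, and it has remained open whether the dependence on $k$ can be made $2^{O(k)}$. We give a deterministic algorithm with running time $2^{O(k)}n^{O(1)}$. This dependence on $k$ is optimal under the Exponential Time Hypothesis. More generally, in time $2^{O(k+g)}n^{O(1)}$ we decide whether deleting at most $k$ vertices leaves a graph of Euler genus, or of orientable genus, at most $g$.

The main tool adapts the irregular-vertex argument of Chuzhoy, Makarychev and Sidiropoulos from drawings with crossings to embeddings in surfaces. After a reduction step, any embedding of Euler genus $O(k+g)$ can be turned into a solution by changing only $O(k+g)$ of its corners.

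## 1 Introduction

An *embedding* of a graph is a drawing on a surface without crossings. The *Euler genus* $\mathrm{eg}(G)$ is the least Euler genus of a surface in which $G$ embeds, and the *genus* of $G$ is the least number of handles of such an orientable surface. In Genus Vertex Deletion, the input is a graph $G$ and integers $k,g$. The goal is to delete at most $k$ vertices so that the rest has Euler genus (or genus) at most $g$. The case $g=0$ is Vertex Planarization, and the case $k=0$ is the graph genus problem. Both are NP-hard [16, 26].

Vertex Planarization is fixed-parameter tractable by graph minor theory. Explicit algorithms were given by Marx and Schlotter [18] and by Kawarabayashi [13]. Jansen, Lokshtanov and Saurabh [12] achieved time $2^{O(k\log k)}n$, which to our knowledge has the best published dependence on $k$. They reduce the treewidth to $w=O(k)$ and then use dynamic programming. Pilipczuk [24] showed that the second step cannot run in time $2^{o(w\log w)}n^{O(1)}$ under the Exponential Time Hypothesis (ETH). So a $2^{O(k)}$ bound needs a different approach. For fixed $g>0$, Kociumaka and Pilipczuk [15] obtained time $2^{C_gk^2\log k}n^{O(1)}$.

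### 1.1 Our Results

**Theorem 1.** *There is a deterministic algorithm with running time $2^{O(k+g)}n^{O(1)}$ that, given an $n$-vertex graph $G$ and integers $k,g$, decides whether $\mathrm{eg}(G-S)\le g$ for some set $S$ of at most $k$ vertices. If so, it outputs $S$ and an embedding of $G-S$. The same holds for orientable genus.*

**Remark.** The polynomial factor has a large constant degree, whereas the algorithm of [12] is linear in $n$. Our algorithm also uses a finite table of graphs, which we show exists but do not list.

**Corollary 1.** *Vertex Planarization can be solved in deterministic time $2^{O(k)}n^{O(1)}$.*

Replacing every edge of a Vertex Cover instance by a $K_5$ containing its ends gives an equivalent instance of Vertex Planarization with the same $k$. Hence time $2^{o(k)}n^{O(1)}$ would contradict ETH [11].

**Corollary 2.** *In deterministic time $2^{O(g)}n^{O(1)}$, we can find an embedding of Euler genus (or genus) at most $g$, or decide that none exists.*

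The proof also uses the following structural theorem. Define the *weight* of a vertex set $X$ in $G$ as $2|X|+\mathrm{eg}(G-X)$.

**Theorem 2.** *There is an absolute constant $r$ such that every graph with $r$ pairwise disjoint vertex sets, each of weight at most $t$, has Euler genus $O(t)$.*

Three sets are not enough, as $K_{3,n}$ shows.

### 1.2 Our Techniques

Chuzhoy, Makarychev and Sidiropoulos [5] compare the planar embedding of a 3-connected graph with an arbitrary drawing of it. They call a vertex *irregular* if its rotations in the two drawings differ. They bound the number of irregular vertices by charging each to a pair of faces whose boundaries cross in the second drawing. Long chains of 2-separators, which they call tunnels, need separate treatment.

We follow this plan for two embeddings in surfaces. There are now no crossings to charge to. Instead, the face boundaries of the first embedding have intersection numbers modulo 2 in the second, and the resulting matrix has rank at most $g$. A column basis gives at most $g$ faces that serve as anchors. We show that every irregular face lies on a short path between anchors. Once tunnels are removed, the union of these paths has linear size. Tunnels are removed by replacing large planar pieces with equivalent small ones. This step uses another idea of [5], rerouting edges along paths.

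Suppose now that $G$ is given with an embedding of Euler genus $O(k+g)$. It remains to find the $O(k+g)$ corners that must change. The effect of a change depends only on the topological type of this set of corners. There are only $2^{O(k+g)}$ types, and we can find a representative of each.

In general $G$ may have large genus. We then use iterative compression, nested to constant depth, to collect $r$ disjoint sets of small weight. Theorem 2 bounds the genus of the graph that remains.

### 1.3 Other Related Work

**Genus.** Mohar [19] gave a linear-time embedding algorithm for every fixed surface. The extended abstract [14] gives another and describes its dependence on $g$ as singly exponential. This is sometimes quoted as $2^{O(g)}n$, but we know of no proof of that bound. Colin de Verdière and Magnard [6] proved a bound of $2^{\mathrm{poly}(g)}n^2$. Excluded minors for a surface have almost quadratic size [10]. Crossing number at most $k$ can be decided in time $2^{O(k\log k)}n$ [17].

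**Borrowed tools.** Mohar and Robertson [20] bounded the number of polyhedral embeddings of a graph in a fixed surface. The rank of the intersection form is also the main tool in [9]. We use protrusion replacement [3], iterative compression [25], color coding [1], tree–cotree decompositions [8] and the rank-based method [2]. Our encoding of types is in the spirit of Mullin [22], and the search for them is related to embedded subgraph isomorphism [4, 7].

**Organization.** Section 2 fixes notation. Section 3 derives Theorems 1 and 2 from three technical theorems, which are proved in Appendices A, B and C.

## 2 Preliminaries

Graphs may have parallel edges but no loops. *Efficient* means deterministic polynomial time. We allow disconnected surfaces and add the Euler genera of their components, since taking connected sums preserves this total. An embedding is *no worse* than another if its Euler genus is no larger, and it is orientable whenever the other is.

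We treat both variants of Theorem 1 together. All embeddings are *admissible* in the first variant, and only orientable ones are in the second. From now on $g$ denotes Euler genus in both. A *$(k,g)$-solution* is a set $S$ of at most $k$ vertices, together with an admissible embedding of $G-S$ of Euler genus at most $g$. A *relaxed* $(k,g)$-solution is a $(k-j,g+2j)$-solution for some $j\ge0$.

We use two standard facts [21].

- Adding an edge or identifying two vertices raises the Euler genus of an embedding by at most 2, and preserves orientability.
- In a surface of Euler genus $g$, every matrix of mod 2 intersection numbers of cycles has rank at most $g$ over $\mathbb F_2$.

**Gluings.** Every edge has four *flags*, one for each choice of an end and a side. The matching $\alpha$ pairs flags of an edge with the same side, and $\beta$ pairs those with the same end. A *gluing* $c$ is a perfect matching of the flags in which paired flags are at the same vertex. Its pairs are *corners*.

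The cycles of $\beta\cup c$ are *copies* of vertices, and the cycles of $\alpha\cup c$ are *faces*. They define a cellular embedding of the graph whose vertices are the copies. If $\alpha\cup\beta\cup c$ has $\kappa$ components, its Euler genus is
$$\mathrm{eg}(c)=2\kappa-\#\text{copies}+|E|-\#\text{faces}.$$
It is orientable iff $\alpha\cup\beta\cup c$ is bipartite. Swapping the names of the two sides of an edge does not change the embedding.

An *$S$-gluing* is one in which each vertex outside $S$ has at most one copy. Cellular embeddings of $G$ are thus $\emptyset$-gluings. An $S$-gluing gives a no worse embedding of $G-S$. Conversely, an embedding of $G-S$ gives a no worse $S$-gluing, by giving every edge-end at $S$ its own copy.

**Definition.** Given an embedding $c$ and a gluing $c'$, a corner of $c$ is *irregular* if it does not belong to $c'$.

The *radial graph* $R$ of a cellular embedding has a *node* for each vertex and each face, and an edge for each corner. It is drawn in the same surface. Each region of $R$ is a quadrilateral containing exactly one edge of $G$.

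**Observation 1.** *Let $x,y$ be flags at a vertex $u$, joined by a path in $\alpha\cup c'$ that starts and ends with pairs of $\alpha$. Suppose $\{x,x'\},\{y,y'\}$ are distinct corners of $c'$. Replacing them by $\{x,y\},\{x',y'\}$ adds one face, adds at most one copy of $u$, and gives a no worse gluing.*

**Proof.** The path closes up into a new face. The number of copies changes by at most one. The number $\kappa$ can grow only if a copy is added, and then only by one. So the Euler genus does not grow. The path has odd length, so bipartiteness is preserved. ∎

We also use the following two results.

**Theorem 3** ([6]). *For every fixed finite 2-dimensional simplicial complex, we can efficiently decide whether a given graph embeds in it, and find an embedding if so.*

**Theorem 4** ([1, 23]). *In time $2^{O(q)}N^{O(1)}$, we can construct a family of maps from an $N$-element set to $\{1,\dots,q\}$ such that every subset of size at most $q$ is mapped injectively by one of them.*

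## 3 Proof of Theorem 1

We first handle graphs given with an embedding, and then reduce the general case to this one. Planar inputs are trivial. We may assume that $G$ is connected, since joining its components by bridges changes neither genus of any $G-S$.

### 3.1 Handling Graphs with a Given Embedding

**Theorem 5.** *Suppose we are given $G$, an embedding of it of Euler genus at most $h$, a vertex set $U$ with $|U|\le h$, and integers $k,g\le h$. If there is a $(k,g)$-solution avoiding $U$, then in time $2^{O(h)}n^{O(1)}$ we can find a relaxed $(k,g)$-solution avoiding $U$. If $U=\emptyset$, we find a $(k,g)$-solution.*

Fix a set $P$ of protected vertices. A *piece* is a subgraph $H$ with a *boundary* $\partial\subseteq V(H)$, such that each other vertex of $H$ lies outside $P$ and has all its edges in $H$. These other vertices are *inner*. The graph is *$P$-reduced* if every planar piece with $|\partial|\le6$ has at most $K$ edges, where $K$ is an absolute constant fixed in Appendix A. A $P$-reduced graph is also $P'$-reduced for every $P'\supseteq P$.

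**Theorem 6.** *Given a connected nonplanar graph $G$ and a set $P$, we can efficiently compute a connected $P$-reduced graph $G'$ containing $P$, with the following properties.*

*(a) A $(k,g)$-solution avoiding $P$ for either graph can be efficiently turned into a relaxed $(k,g)$-solution avoiding $P$ for the other. If $P=\emptyset$, the result is a $(k,g)$-solution.*

*(b) For $S\subseteq P$, an embedding of $G-S$ can be efficiently turned into a no worse embedding of $G'-S$.*

Part (a) with $k=0$ shows that $\mathrm{eg}(G')=\mathrm{eg}(G)$. The next theorem is our main technical result.

**Theorem 7.** *There is an absolute integer constant $C$ with the following property. Let $G$ be connected, nonplanar and $P$-reduced, with a cellular embedding $c$ of Euler genus $h$. For $i=1,\dots,r$, let $c_i$ be an $S_i$-gluing, where $S_i\subseteq P$. Then there is a set $\Gamma$ of corners of $c$ with*
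$$|\Gamma|\le C\Big(h+|P|+\sum_i\mathrm{eg}(c_i)\Big)$$
*such that, for each $i$, some $S_i$-gluing no worse than $c_i$ has all its irregular corners in $\Gamma$.*

**Theorem 8.** *Suppose we are given a cellular embedding of a connected graph of Euler genus $h$, a vertex set $U$, and integers $m,k,g$. Suppose that some set $S$ of at most $k$ vertices outside $U$ has an admissible $S$-gluing of Euler genus at most $g$ with at most $m$ irregular corners. Then we can find a $(k,g)$-solution avoiding $U$ in time $2^{O(m+h)}n^{O(1)}$.*

**Proof of Theorem 5.** Apply Theorem 6 with $P=U$, and carry the given embedding over to $G'$. The graph $G'$ has a $(k-j,g+2j)$-solution $S$ avoiding $U$, where $j=0$ if $U=\emptyset$. Apply Theorem 7 with $r=1$ and $P=U\cup S$. It shows that this solution can be realized by an $S$-gluing with $O(h)$ irregular corners. Run Theorem 8 for each permitted $j$, and carry the result back to $G$. ∎

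**Proof of Corollary 2.** Insert the edges one at a time, maintaining an admissible embedding of Euler genus at most $g$. Each insertion gives Euler genus at most $g+2$. Then apply Theorem 5 with $k=0$ and $U=\emptyset$. If it fails, a subgraph of $G$ has no suitable embedding. ∎

### 3.2 Disjoint Sets of Small Weight

**Proof of Theorem 2.** Let $r=4C$, let $X_1,\dots,X_r$ be the sets, and let $P$ be their union. By Theorem 6, we may assume that $G$ is $P$-reduced. Let $c$ be an embedding of minimum Euler genus $h$. Apply Theorem 7 with $S_i=X_i$ to get a set $\Gamma$ with $|\Gamma|\le C(h+2rt)$.

The sets are disjoint, so some $X_i$ is incident with at most $|\Gamma|/r$ corners of $\Gamma$. A vertex with $d$ irregular corners has at most $\max(1,d)$ copies. Identifying the copies in the corresponding gluing gives an embedding of $G$. Therefore
$$h\le t+2|\Gamma|/r\le t+h/2+4Ct,$$
and so $h=O(t)$. ∎

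### 3.3 General Graphs

Let $t=2k+g+2$. We use two recursive procedures. Each receives a graph $G$ and a list $X_1,\dots,X_j$ of pairwise disjoint sets of weight at most $t$, where $j\le r$. Write $U$ for their union. When $j=r$, Theorem 2 and Corollary 2 provide an embedding of Euler genus $O(t)$, so Theorem 5 applies.

**Procedure Avoid.** It also receives $t'\le t-2$. It finds a set disjoint from $U$ of weight at most $t'$, if there is one.

If $j=r$, run the Euler genus variant of Theorem 5 for all pairs $(k',g')$ with $2k'+g'=t'$. Relaxing a solution preserves the bound on its weight.

If $j<r$, insert the edges one at a time, maintaining a set $X$ as required. After an insertion, $X$ has weight at most $t'+2\le t$ in the current graph $G'$. For each $W\subseteq X$ with $2|W|\le t'$, call Avoid on $G'-W$ with bound $t'-2|W|$ and list $X_1,\dots,X_j,X\setminus W$. If a call returns $X'$, continue with $X'\cup W$. If $G'$ has a suitable set, the call succeeds when $W$ is its intersection with $X$. If $G'$ has none, then neither does $G$.

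**Procedure Solve.** It also receives $k'\le k$. It finds a $(k',g)$-solution, provided that one avoiding $U$ exists. The output need not avoid $U$.

If $j=r$, run Theorem 5 with no forbidden vertices.

If $j<r$, use Avoid to find a set $X$ disjoint from $U$ of weight at most $t-2$. The promised solution shows that one exists. For each $W\subseteq X$ with $|W|\le k'$, call Solve on $G-W$ with budget $k'-|W|$ and list $X_1,\dots,X_j,X\setminus W$. Add $W$ to any solution returned. The promise holds when $W$ is the intersection of $X$ with the promised solution.

The recursion has constant depth, and every call makes at most $2^t(|E|+1)$ further calls. So Solve, started with the empty list and $k'=k$, runs in time $2^{O(k+g)}n^{O(1)}$. This proves Theorem 1. ∎

## Appendix A: Proof of Theorem 6

### A.1 Models

Let $\partial$ be a set of at most six labels. Take a compact surface with boundary, label finitely many boundary points, and identify points with equal labels. Add an isolated point for each unused label. We call the resulting space a *model*. A graph $H$ with $\partial\subseteq V(H)$ *fits* the model if it embeds there with each vertex of $\partial$ at its own point.

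**Lemma 1.** *For a fixed model, we can efficiently decide whether $H$ fits it, and find the embedding.*

**Proof.** Choose $M$ so that $K_M$ does not embed in the model. Attach $K_{M+j}$ at the $j$th vertex of $\partial$, both in $H$ and in the model, and apply Theorem 3.

The image of a clique has no cut point, so it lies within one attached clique of the complex. Going from the largest to the smallest, each clique must cover its own counterpart. If a vertex of $\partial$ has an edge in $H$, it must therefore be at the attachment point. Otherwise we may move it there. The rest of $H$ lies in the model. ∎

**Lemma 2.** *There is a finite set $\mathcal M$ of models with the following property. Let $G=H\cup J$, where $H$ is planar, $H$ and $J$ are edge-disjoint, and they share only a set $\partial$ of at most six vertices. From any embedding of $G$ we can efficiently compute a no worse one, in which $H$ lies in a copy of a model of $\mathcal M$ that meets $J$ only in $\partial$.*

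**Proof.** Let $g$ be the current Euler genus. Suppose that at some point we find a no worse embedding of $J$ of Euler genus at most $g-13$. We then embed $H$ in a sphere, make at most six identifications, and restart with smaller Euler genus. So we may assume that this never happens.

A *bridge* of $H$ is an edge between vertices of $\partial$, or a component $Y$ of $H-\partial$ together with its edges to $\partial$, called *legs*. Since $H$ is planar, only $O(1)$ bridges have three or more attachments.

Bridges with at most one attachment can be erased, and redrawn at the end in $O(1)$ small discs. Suppose that two or more bridges have attachments exactly $u,v$. Each stays planar when the edge $uv$ is added, because another supplies a $u$–$v$ path. So we keep just one such path, and at the end redraw all these bridges in a thin disc along it. A bridge that is a single edge also lies in a thin disc.

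There remain $O(1)$ bridges with connected interior $Y$. Make the embedding cellular. Let $N$ be a regular neighborhood of $Y$, together with the faces whose boundaries lie in $Y$. Every boundary circle of $N$ is crossed by a leg.

Let $N$ have Euler genus $\gamma$ and $f$ boundary circles. Removing $N$ and capping these circles splits its component of the surface into at most six parts, since each part contains a vertex of $\partial$. This lowers the Euler genus by at least $\gamma+2(f-6)$. Hence $\gamma$ and $f$ are bounded.

A *run* is a maximal sequence of consecutive legs on a circle that end at the same vertex. We claim that each circle has $O(1)$ runs. Otherwise, for some $u\ne v$, it has $2q$ legs that alternate between $u$ and $v$, where $q=20$. Replace $Y$ by a single vertex joined to these legs, with $u$ and $v$ alternating in its rotation. Cut the surface along the resulting $2q$ edges. This raises the Euler characteristic by $2q-3$.

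The boundary now consists of $2q$ segments, each joining a copy of $u$ to a copy of $v$. Orient the boundary circles, using the orientation of the surface if there is one. Then $q$ segments run from $u$ to $v$, and $q$ run from $v$ to $u$. Glue the two groups by a uniformly random bijection, matching $u$ with $u$ and $v$ with $v$.

The copies of $u$ after gluing correspond to the cycles of a uniformly random permutation of $q$ elements. The same holds for $v$. So the expected total number $p$ of copies is $2\sum_{i\le20}1/i<8$. Trying all bijections, we find one with $p\le7$. Identify the copies of $u$, and those of $v$. We obtain a connected surface, whose Euler characteristic exceeds the original one by
$$(2q-3)+(p-q)-2(p-2)=q+1-p\ge14.$$
Orientability is preserved, and $J$ is still embedded. This contradicts our assumption and proves the claim.

Finally, reroute the legs of each run along the boundary of $N$ to the first leg of the run, and then along that leg. The bridge now lies in $N$ together with $O(1)$ thin strips ending in $\partial$. Only finitely many models arise in this way. ∎

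### A.2 Replacing Pieces

The *signature* of a planar piece $(H,\partial)$ with $|\partial|\le6$ records two things:

- which pairs of boundary vertices are connected in $H$;
- for each $A\subseteq\partial$, each $j\le6$ and each model of $\mathcal M$, whether deleting $A$ and at most $j$ inner vertices can leave a graph that fits the model.

There are finitely many signatures, and Lemma 1 computes them efficiently. For each signature that occurs, fix a planar representative in which every component meets the boundary. Let $K$ be the largest number of edges in a representative.

As long as there is a planar piece with $|\partial|\le6$ and more than $K$ edges, replace it by its representative. To find such a piece, try all sets $\partial$ and all unions of at most $K+1$ of their bridges. Each replacement keeps the graph connected and removes edges.

It remains to transfer a solution $S$ across one replacement, in either direction. First suppose that $S$ contains more than six inner vertices of the piece. Remove them from $S$. If $P=\emptyset$, add $\partial$ to $S$, and embed the rest of the piece in a sphere. If $P\ne\emptyset$, embed the piece in a sphere and reattach it, at a cost of at most 12 in Euler genus. The result is then a relaxed solution.

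So assume that $S$ contains at most six inner vertices. Apply Lemma 2 to $H-S$ inside $G-S$. By equality of signatures, the other piece fits the same model after deleting the same boundary vertices and no more inner vertices. Substituting it proves (a). If $S\subseteq P$, then no inner vertex is deleted, which proves (b). ∎

## Appendix B: Proof of Theorem 7

Let $\Sigma$ be the surface of $c$, and let $R$ be its radial graph. Since $G$ is nonplanar, $\Sigma$ is not a sphere. A cycle is *$Y$-essential* if it does not bound a disc whose interior avoids $Y$.

### B.1 Closures and Trimming

Let $Y\supseteq P$ be a set of nodes. A *$Y$-curve* is a path in $R$ of length at most 6 whose ends are distinct nodes of $Y$, or a $Y$-essential cycle in $R$ of length at most 6. Let $Y^+$ consist of $Y$ and all nodes of $Y$-curves. This operation is monotone.

**Lemma 3.** *The set $Y$ spans $O(|Y|+h)$ edges of $R$, and $|Y^+|=O(|Y|+h)$.*

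**Proof.** Call a $Y$-curve *elementary* if it is a path with no inner node in $Y$, or a cycle with at most one node in $Y$. Consider a family of elementary curves that are pairwise disjoint outside $Y$. Regard $Y$ as a set of marked points. By Euler's formula, the family has $O(|Y|+h)$ isotopy classes.

If a class has $q\ge2$ curves, two of them bound an unmarked region containing the others. This region is an annulus, or a disc with two corners that may coincide. The edges of $G$ inside it form a planar piece with at most six boundary vertices. There is an edge between any two consecutive curves, so $q\le K+1$. Hence the family has size $O(|Y|+h)$. Taking single edges of $R$ as the curves gives the first assertion.

Now add the nodes of a maximal such family to $Y$, and repeat. An original $Y$-curve that is not yet contained in the current set contains an elementary curve with a node outside that set. By maximality, it gains a node in the next round. So seven rounds cover $Y^+$, and each preserves the bound $O(|Y|+h)$. ∎

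We also need to *trim* a graph $H\supseteq P$ that is cellularly embedded in $\Sigma$. Consider a radial cycle bounding a disc whose interior avoids $P$.

- If it has length 2, delete everything inside the disc.
- If it has length 4, with vertices $u,v$, and the disc contains at least two edges of $H$, replace its contents by one edge $uv$.

Repeat while possible, and call the result $H'$.

**Lemma 4.** *The radial graph of $H'$ is a subgraph of that of $H$. All its 2-cycles are $P$-essential, and each of its 4-cycles is $P$-essential or bounds a quadrilateral. For $S\subseteq P$, every $S$-gluing of $H$ gives a no worse $S$-gluing of $H'$. Every $S$-gluing of $H'$ extends to a no worse $S$-gluing of $H$, whose irregular corners join the same pairs of nodes.*

**Proof.** The first two statements follow from the construction. In the second operation the disc contains a $u$–$v$ path, because the two faces on the 4-cycle are distinct. Its inner vertices avoid $S$. To pass to $H'$, keep this path and suppress its inner vertices.

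To return, draw the contents of each disc as in $H$, either along the edge $uv$ or at the corner from which they were deleted. This changes neither the genus nor orientability, and creates no irregular corner inside the disc. ∎

### B.2 Bounding the Irregular Corners

Let $G_0$ be obtained by trimming $G$. Let $A_0$ consist of $P$ and one face of $G_0$ at each vertex of $P$, and put $A=A_0^+$. All closures are taken in $R$. Fix $i$, and write $S=S_i$.

**Step 1: Fans.** A face of $G_0$ that is incident with $S$ and not in $A$ has exactly one corner at $P$. Otherwise it would lie on an $A_0$-curve of length 2.

Around each $s\in S$, group these faces into maximal consecutive runs, called *fans* with *hub* $s$. Fans are separated around $s$ by faces in $A$. Delete the edges at $s$ between consecutive faces of each fan. The faces of a fan are distinct, so they merge into a disc, which we call a *fan face*. Let $G_1$ be the resulting cellularly embedded graph. Trim it to get $G_2$, with radial graph $R_2$.

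For $B\supseteq A$, let $\widehat B$ be the set of nodes of $R_2$ that are fan faces or belong to $B$. It contains $S$ and all faces at $S$.

**Claim 1.** *Let $Q$ have length at most 4 in $R_2$. Suppose it is a path with distinct ends in $\widehat B$, or a $P$-essential cycle. Then all nodes of $Q$ lie in $\widehat{B^+}$.*

**Proof.** Cut $Q$ at its nodes in $\widehat B$. We may thus assume that it is a path with no inner node in $\widehat B$, or a cycle with at most one node in $\widehat B$. We may also assume that it has a node outside $\widehat B$, and hence avoids $S$. If $Q$ contains no fan face, it is a $B$-curve.

Otherwise, consider each edge of $Q$ from a vertex $w$ to a fan face with hub $s$. Replace it by a path $w,F,s$, where $F$ is a face of the fan at that corner of $w$. The length becomes at most 6.

If $Q$ was a path, we get a path between distinct nodes of $B$, or a cycle that leaves a hub through two different fans. Such a cycle has a face of $A$ on each side, so it is $B$-essential.

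If $Q$ was a cycle and both replacements use the same $F$, omit $s$. The resulting cycle is isotopic to $Q$ in $\Sigma\setminus P$, so it is $B$-essential. If they use different faces, we get a cycle through $s$. Suppose that it bounds a disc whose interior avoids $B$. Near $s$ this disc lies within the fan, since the other side contains a face of $A$. Pushing the cycle off $s$ into the fan then shows that $Q$ is not $P$-essential, a contradiction.

In every case, the nodes of $Q$ other than fan faces lie on a $B$-curve. ∎

**Step 2: Irregular faces.** Call a face of $G_2$ *plain* if it is not in $\widehat{A^+}$. By Claim 1 and Lemma 4, a plain face lies on no radial 2-cycle, and every radial 4-cycle through it bounds a quadrilateral. In particular, its boundary is a cycle that avoids $S$. We use the same letter for a plain face and its boundary cycle. Distinct plain faces have distinct cycles, because $\Sigma$ is not a sphere.

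Given an $S$-gluing of $G_2$, call a plain face *regular* if its cycle bounds a face of that gluing. Otherwise call it *irregular*. Among the $S$-gluings of $G_2$ no worse than $c_i$, choose $c'$ with the most regular faces.

Let $F$ be plain. In $\Sigma$, the other edge-ends at vertices of $F$ all lie on one side of $F$, in a cyclic order. Between two consecutive ones, a face $L$ follows $F$ along a walk $Q$, which may be a single vertex.

The face $L$ meets $F$ only at vertices of $Q$. Indeed, a corner of $L$ at another vertex $w$ of $F$ forms a radial 4-cycle with any corner of $L$ along $Q$. That cycle bounds a quadrilateral, whose edge would put $w$ on $Q$.

Call $L$ a *switch* of $F$ if, in $c'$, the two edge-ends lie on opposite sides of $F$ when compared along $Q$. If $L$ is plain, then the cycles $F$ and $L$ meet exactly in $Q$. Their intersection number in $c'$ is then 1 iff $L$ is a switch.

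**Claim 2.** *If $F$ is irregular and $u$ is a vertex of $F$, then $F$ has a switch that is not incident with $u$.*

**Proof.** Suppose not. Then in $c'$, all other edge-ends at the vertices of $F-u$ lie on one side of the path $F-u$. On its other side, a face of $c'$ follows all of $F$, from a flag $x$ at $u$ to a flag $y$ at $u$. Since $F$ is irregular, $\{x,y\}\notin c'$.

Apply Observation 1. This makes $F$ regular. It alters only a face that visits $u$ twice, so all regular faces remain regular. If $u$ still has one copy, we contradict the choice of $c'$.

Otherwise $u$ has two copies, one containing $\{x,y\}$ and the other containing $\{x',y'\}$. For each regular face, reserve one face of the gluing that it bounds. Use the new face for $F$, and unaltered faces for the others.

Some corner of the first copy is not in a reserved face. If all were, they would correspond to distinct corners at $u$ in $\Sigma$, forming a closed cycle on a proper subset of the edges at $u$. This is impossible.

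Exchange partners between this corner and $\{x',y'\}$, respecting the bipartition if there is one. The two copies merge, at most one face is lost, and all reserved faces survive. We obtain an $S$-gluing no worse than $c'$ with more regular faces, a contradiction. ∎

**Step 3: Counting irregular faces.** Let $\Omega$ be the matrix of intersection numbers, in $c'$, of the plain faces. Its rank is at most $\mathrm{eg}(c_i)$. An entry is nonzero only if the two faces *touch*, that is, share a vertex.

By a *basis* of a set of faces we mean a subset whose columns in $\Omega$ form a basis for the span of their columns. A row that is nonzero on the set is also nonzero on its basis. Define:

- $Z_1^i$, a basis of all plain faces;
- $Z_2^i$, a basis of the plain faces outside $Z_1^i$;
- $B_1=\big(A^+\cup\bigcup_j(Z_1^j\cup Z_2^j)\big)^+$;
- $Z_3^i$, a basis of the plain faces with no vertex in $B_1$;
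- $B_2=\big(B_1\cup\bigcup_jZ_3^j\big)^+$, $B_3=B_2^+$ and $B_4=B_3^+$.

The unions run over all indices $j=1,\dots,r$, so $B_1,\dots,B_4$ do not depend on $i$. Let $\Gamma$ be the set of edges of $R$ spanned by $B_4$. A constant number of applications of Lemma 3 gives
$$|\Gamma|=O\Big(h+|P|+\sum_j\mathrm{eg}(c_j)\Big).$$

**Claim 3.** *Every irregular face $F$ belongs to $B_2$.*

**Proof.** Assume that $F\notin B_1$. By Claim 2, $F$ has at least two distinct switches. We first show that $F$ touches two distinct faces of $Y=\widehat{A^+}\cup Z_1^i\cup Z_2^i$.

This is clear if both switches are in $Y$. Otherwise one of them is plain and outside $Z_1^i$. The row of $F$ is then nonzero on both $Z_1^i$ and $Z_2^i$, and so $F$ touches a face of each.

If these two faces touched $F$ at different vertices, $F$ would lie on a path of length 4 between them. Claim 1 would then give $F\in B_1$. So they touch $F$ at the same vertex $u$, and Claim 1 gives $u\in B_1$.

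By Claim 2, $F$ has a switch $L$ not incident with $u$. Let $w$ be a common vertex of $F$ and $L$. There are three cases.

1. If $L$ is not plain, take the path $u,F,w,L$.
2. If $L$ is plain and has a vertex $u'\in B_1$, take the path $u,F,w,L,u'$, or $u,F,u'$ if $w=u'$.
3. Otherwise the row of $F$ is nonzero on $Z_3^i$. So $F$ touches some $L'\in Z_3^i$ at a vertex $w'\notin B_1$. Take the path $u,F,w',L'$.

In each case Claim 1 gives $F\in B_2$. ∎

**Step 4: From faces to corners.** Rename the sides of the edges in $c'$ so that each regular face occupies the same sides as in $\Sigma$. This is consistent, since two regular faces sharing an edge occupy different sides of it in both embeddings. Now all irregular corners lie on faces of $\widehat{B_2}$.

A vertex with an irregular corner has at least two. It therefore lies on a radial 2-cycle, or on a path of length 2 between faces of $\widehat{B_2}$. By Claim 1, it is in $B_3$.

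Extend $c'$ to $G_1$ by Lemma 4. Put each edge $sw$ deleted in Step 1 back into its original corner at $w$, giving it its own copy of $s$. If that corner is irregular, place the edge next to one of its two flags. Adding these pendant edges does not change the genus or orientability.

We now have an $S$-gluing of $G_0$. Each irregular corner at a vertex $w\notin S$ has $w\in B_3$. Its face either is in $B_2$, or belongs to a fan and so lies on a path of length 2 from $w$ to a hub. In both cases the face is in $B_4$.

Consider a face $F\notin B_4$ incident with $S$. It has exactly one corner at $S$, and none of its other corners is irregular. If this one corner is irregular, Observation 1 restores it without making the gluing worse. Do this for every such $F$.

Every remaining irregular corner has both ends in $B_4$. This stays true when we extend the gluing to $G$ by Lemma 4. So all irregular corners lie in $\Gamma$. ∎

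## Appendix C: Proof of Theorem 8

We view a set $\Gamma$ of corners as a subgraph of $R$. The two flags of a corner correspond to the two sides of its radial edge. Removing $\Gamma$ from $c$ breaks the vertex cycles and face cycles that meet $\Gamma$ into paths, called *vertex arcs* and *face arcs*. A gluing that contains $c\setminus\Gamma$ is specified by a matching of the flags of $\Gamma$, whose pairs we call *new corners*.

### C.1 Similar Sets of Corners

Nodes are of three *kinds*: faces, vertices in $U$, and other vertices. Two sets $\Gamma,\Gamma^*$ are *similar* if there is an isomorphism $\phi:\Gamma\to\Gamma^*$ that

- preserves kinds,
- extends to a homeomorphism of regular neighborhoods, and
- preserves the class in $H_1(\Sigma;\mathbb F_2)$ of every cycle.

**Lemma 5.** *Let $\Gamma,\Gamma^*$ be similar, and let $c'\supseteq c\setminus\Gamma$ be an $S$-gluing. Then there is a $\phi(S\cap V(\Gamma))$-gluing $c^*\supseteq c\setminus\Gamma^*$ with the same Euler genus and orientability.*

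**Proof.** The homeomorphism gives a bijection between the flags of $\Gamma$ and those of $\Gamma^*$, which respects vertex arcs and face arcs. Use it to transport the new corners. This preserves the numbers of copies and faces. It remains to consider the number of components and orientability.

For $\eta\in\mathbb F_2$, an *$\eta$-coloring* assigns bits to the flags so that the bits in each pair of $\alpha$ or $\beta$ sum to $\eta$. It is *valid* for a gluing if this also holds for its corners. A gluing has $2^\kappa$ valid 0-colorings. It has a valid 1-coloring iff it is orientable.

Let $D(f)$ be the set of corners of $c$ on which an $\eta$-coloring $f$ fails. Every node has even degree in $D(f)$, since the cycles of $\alpha\cup c$ and $\beta\cup c$ have even length. Complementing $f$ on one edge of $G$ adds the boundary of its quadrilateral to $D(f)$. So the sets $D(f)$ form exactly one homology class $w_\eta$, and each arises from two complementary colorings.

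A coloring $f$ is valid for $c'$ iff $D(f)\subseteq\Gamma$ and $f$ satisfies the new corners. At each vertex, $D(f)$ determines the colors of the flags of $\Gamma$ up to complementation. So the last condition depends only on $D(f)$, and it is preserved by $\phi$. Since $\phi$ also preserves membership in $w_\eta$, the gluings $c'$ and $c^*$ have equally many valid $\eta$-colorings. ∎

**Lemma 6.** *In time $2^{O(m+h)}n^{O(1)}$, we can compute a family of sets of at most $m$ corners such that every set of at most $m$ corners is similar to a member.*

**Proof.** Take a breadth-first search tree $T$ of $R$, and call the depth of a node its *level*. By the tree–cotree decomposition, there is a set $E_0$ of $h$ further edges such that $\Sigma\setminus(T\cup E_0)$ is an open disc. Push each edge of $T\cup E_0$ slightly to one side, keeping its ends fixed. The complement of the pushed graph is a disc, and the edges of $R$ are pairwise noncrossing chords of it.

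Call an end of an edge of $R$ a *dart*. Walking around the pushed tree from its root lists the darts in *tree order*. The ends of the pushed edges of $E_0$ divide this list into $2h+1$ *segments*. The boundary of the disc visits the same segments in another order, possibly reversing some. This gives the *disc order*.

The *code* of a set $\Gamma$ records:

- the number of its darts in each segment;
- their matching into edges, which is noncrossing in disc order;
- their partition into nodes, which is noncrossing in tree order;
- the kind of each node.

By the Catalan bounds there are $2^{O(m+h)}$ codes with at most $m$ edges, and we can list them in that time.

Sets with the same code are similar. Indeed, tree order gives the rotation at each node, relative to an orientation of a neighborhood of the tree. The segments containing the darts of an edge determine the homotopy class of the loop obtained by closing it through the tree. They therefore determine its homology class, and whether it is one-sided. For the same reason, $\Gamma$ is similar to any node-disjoint union of sets having the codes of its components.

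Fix a code. By Theorem 4, we may assume that the nodes of $R$ have $2m$ colors, and that the nodes of the unknown set $\Gamma$ have distinct colors. For each component of the code and each set of colors, we search for a realization whose nodes use each of these colors exactly once. Dynamic programming over color sets then selects disjoint realizations of all components.

For one component, first guess the levels of its nodes. The component is connected and levels differ by one along edges, so there are $2^{O(m)}n^{O(1)}$ guesses. Introduce one variable for each of its darts, ranging over the darts of $R$.

Segments, kinds and levels give unary constraints. The order gives binary constraints between variables that are consecutive in disc order. The edges give binary constraints along a noncrossing matching.

We must also force the darts of each node to lie at one node of $R$. Two darts at level $\lambda$ lie at the same node iff the walk around the tree between them stays at levels at least $\lambda$. So the requirement is a known lower bound on the levels in each gap between variables that are consecutive in tree order. Split each gap at the ends of segments. Each part then constrains two variables that are consecutive in disc order, or one variable, or none.

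The constraint graph is thus outerplanar, and has treewidth at most 2. We solve it by dynamic programming, also recording the set of colors used by the first darts of the nodes and forbidding repetitions. This takes time $2^{O(m)}n^{O(1)}$. Distinct colors ensure that distinct nodes have distinct images. ∎

### C.2 Choosing the New Corners

**Lemma 7.** *Given a set $\Gamma$ of at most $m$ corners and a set $S$ of vertices of $\Gamma$, we can find in time $2^{O(m)}n^{O(1)}$ an admissible $S$-gluing containing $c\setminus\Gamma$ of minimum Euler genus, if one exists.*

**Proof.** At each vertex of $S$, we may close every vertex arc into its own copy. This only splits vertices within the surface, so it makes no gluing worse. The numbers of copies and components are now fixed, and the task is to maximize the number of faces.

In the orientable variant, try every set $D\subseteq\Gamma$ in the class $w_1$. It determines a 1-coloring up to complementation, and we allow only new corners that satisfy this coloring.

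We build the new faces one at a time, appending one face arc in each step. A *state* consists of the set of face arcs used and the two end flags of the unfinished face, if there is one. There are $2^{O(m)}$ states. A partial solution is a set $M$ of new corners, and its value is the number of completed faces.

The state determines which completions $M'$ are possible and how many faces they add. The only further requirement is that each vertex outside $S$ ends up with a single copy. Choose one root arc at each such vertex, and make all arcs at $S$ roots.

For a set $X$ of non-root vertex arcs, let $a_M(X)=1$ if no corner of $M$ joins an arc in $X$ to an arc outside $X$. Otherwise let $a_M(X)=0$. Then
$$\sum_X a_M(X)\,a_{M'}(X)=2^{\#\{\text{copies containing a non-root arc and no root}\}}.$$
This sum is odd exactly when $M\cup M'$ meets the requirement.

For each state, scan the partial solutions in order of decreasing value. Keep one only if its vector $a_M$ is linearly independent, over $\mathbb F_2$, of those already kept. At most $2^m$ remain.

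A discarded vector is a sum of kept vectors of at least the same value. If it has odd product with $a_{M'}$, then so does one of them. Hence an optimal solution survives. ∎

To prove Theorem 8, compute the family of Lemma 6. For each member, and each set of at most $k$ of its vertices outside $U$, apply Lemma 7. The irregular corners of the promised gluing form a set similar to some member. By Lemma 5, one of these calls returns an admissible gluing of Euler genus at most $g$, and hence a $(k,g)$-solution avoiding $U$. The total time is $2^{O(m+h)}n^{O(1)}$. ∎
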